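\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{lem}{Lemma}[section]
\newtheorem{propn}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\den}{\operatorname{den}}
\newcommand{\lcm}{\operatorname{lcm}}

\begin{document}
\title{Quasipolynomial Bounds for Double Polynomial Recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,P_2\in\Z[n]$ be monomials of different positive degrees. We prove that there is a constant $c>0$ such that, for large $N$, every $A\subseteq\{1,\dots,N\}^2$ of density at least $\exp(-(\log N)^c)$ contains three points
\[(x_1,x_2),\qquad (x_1+P_1(n),x_2),\qquad (x_1,x_2+P_2(n))\]
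with $n\geq1$. Earlier results, even for $P_1(n)=n$ and $P_2(n)=n^2$, required density $(\log N)^{-c}$. In dynamical terms, a set of measure $\delta$ recurs under $T_1^{P_1(n)}$ and $T_2^{P_2(n)}$ jointly, for any two commuting transformations, at a time $n$ that is quasipolynomial rather than exponential in $1/\delta$.
\end{abstract}
\maketitle

\setlength{\parskip}{4pt}

\section{Introduction}

\subsection{Background}
A recurrence theorem asserts that a set of positive measure returns to itself at times of a prescribed kind. The basic quantitative question is how long one has to wait. For polynomial times the qualitative picture is well understood. Extending the theorem of Furstenberg \cite{F} and S\'ark\"ozy \cite{S} on square differences, Bergelson and Leibman \cite{BL} showed that if $T_1,\dots,T_\ell$ are commuting invertible measure preserving transformations of a probability space, $\mu(A)>0$, and $P_1,\dots,P_\ell\in\Z[n]$ vanish at $0$, then
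\begin{equation}\label{BL}
\mu(A\cap T_1^{-P_1(n)}A\cap\dots\cap T_\ell^{-P_\ell(n)}A)>0
\end{equation}
for some $n\in\N$. For monomials of distinct degrees, Chu, Frantzikinakis and Host \cite{CFH} obtained the lower bound $\mu(A)^{\ell+1}-\varepsilon$. Neither proof bounds $n$.

Lyall and Magyar \cite{LM} studied the quantitative problem for a single transformation, asking that each of the sets $A\cap T^{-P_i(n)}A$ be non-empty, or nearly as large as in the random case. For non-empty intersections their bounds are exponential in a power of $1/\delta$, where $\delta$ is the density of $A$. For large intersections they are of tower type, and the pair $n,n^2$ is singled out there as the first case of unequal degrees that their method does not reach.

The same pair has been the test case for the joint recurrence in (\ref{BL}). Peluse and Prendiville \cite{PP} found the pattern $x,\,x+n,\,x+n^2$ in all subsets of $\{1,\dots,N\}$ of density $(\log N)^{-c}$; for longer patterns see \cite{Pel} and \cite{SW}. For two commuting transformations the best known result is the following.

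\begin{thm}[Peluse, Prendiville and Shao \cite{PPS}]\label{PPS}
There exists $c>0$ such that, for large $N$, every subset of $\{1,\dots,N\}^2$ of density at least $(\log N)^{-c}$ contains points $(x_1,x_2)$, $(x_1+n,x_2)$, $(x_1,x_2+n^2)$ with $n\neq0$.
\end{thm}

Guo, Miao and Zhan \cite{GMZ} extended this to monomials of distinct degrees in any dimension, using work of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. A density threshold $(\log N)^{-c}$ corresponds to a waiting time $\exp(\delta^{-C})$.

Waiting times of quasipolynomial size $\exp((\log\delta^{-1})^C)$ have recently been established for several other patterns. Kelley and Meka \cite{KM} did this for three-term progressions (for longer ones see \cite{O2}), and Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} for corners. Green and Sawhney \cite{GS} did it for square differences, where a polynomial bound is now available \cite{O1}. Each of these patterns is linear or has only two points.

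\subsection{Statement of Main Results}
We obtain a quasipolynomial bound for the pattern in Theorem \ref{PPS}. Throughout the paper we fix
\[P_1(n)=a_1n^{k_1},\qquad P_2(n)=a_2n^{k_2},\]
where $a_1,a_2$ are non-zero integers and $k_1\neq k_2$ are positive integers.

\begin{thm}\label{ergodic}
There exists $C=C(P_1,P_2)$ with the following property. Let $T_1,T_2$ be commuting invertible measure preserving transformations of a probability space, and let $\mu(A)\geq\delta>0$. Put $N=\exp(C(\log(2/\delta))^C)$. Then there is an integer $1\leq n\leq N$ with
\[\mu(A\cap T_1^{-P_1(n)}A\cap T_2^{-P_2(n)}A)\geq 1/N.\]
\end{thm}

This is a consequence of the following combinatorial statement, which is our main result.

\begin{thm}\label{MainThm}
There exists $c=c(P_1,P_2)>0$ such that if $N\geq N_0(P_1,P_2)$ and $A\subseteq\{1,\dots,N\}^2$ satisfies
\[|A|\geq N^2\exp(-(\log N)^c),\]
then $A$ contains three points
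\begin{equation}\label{config}
(x_1,x_2),\qquad (x_1+P_1(n),x_2),\qquad (x_1,x_2+P_2(n))\qquad\text{with } n\geq1.
\end{equation}
\end{thm}

By projection, the same bound holds on the line.

\begin{cor}\label{cor}
There exists $c=c(P_1,P_2)>0$ such that, for large $N$, every $A\subseteq\{1,\dots,N\}$ with $|A|\geq N\exp(-(\log N)^c)$ contains $x$, $x+P_1(n)$ and $x+P_2(n)$ for some $x$ and some $n\geq1$.
\end{cor}

We do not compute the exponent $c$, and we do not know whether a power saving holds. The restriction to monomials is needed for a rescaling in the proof. The restriction to two directions is needed because we treat $A$ as a matrix, so the analogue of Theorem \ref{ergodic} for three or more transformations is not settled here.

\subsection{An outline of the paper}
In Section \ref{ergsec} we deduce Theorem \ref{ergodic} and Corollary \ref{cor} from Theorem \ref{MainThm}. In Section \ref{mainsec} we reduce Theorem \ref{MainThm} to a main term estimate and two error term estimates, which are proved in Section \ref{lemsec}.

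The one deep result that we quote is the multilinear Weyl inequality of \cite{KMPWW}. It allows each row and each column of $A$ to be replaced, locally, by a trigonometric polynomial with rational frequencies. The denominators that occur are at least polynomially large in $1/\delta$, and removing them all by passing to subprogressions is too expensive. We remove all primes up to a power of $\log(1/\delta)$, together with a few others, and show that the remaining denominators contribute little. In this we follow the philosophy of \cite{GS}. Our large sieve inequality (Proposition \ref{sieve}) plays the part of the level-$d$ inequality used there, which comes from the theory of global hypercontractivity \cite{KLLM}. We prove it by a different, elementary, argument.

The plane presents a further obstacle. The Fourier coefficients of a row depend on the row in an arbitrary way, and likewise for columns. So the error made at a base point $x$ is small only for \emph{most} $x$, and the sparse set $A$ could consist entirely of exceptional points. To exclude this we place $A$ inside a product set on which it has no significant density increment. Product sets were used for corners by Shkredov \cite{Sh}, and this form of regularity is modelled on the spread matrices of Kelley, Lovett and Meka \cite{KLM}; see also \cite{JLLOS}. On each residue class the normalized matrix of $A$ then has nearly bounded Schatten $4$-norm, while the error has small Schatten $4/3$-norm on average. This is the main new step, and it is carried out in Section \ref{bilsec}.

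The two appendices contain the proof of the large sieve inequality and two estimates for complete averages.

\subsection{Notational convention}
We write $[N]=\{1,\dots,N\}$ and $e(t)=e^{2\pi it}$. The denominator of $\theta\in\Q/\Z$ is $\den\theta$, and $\tau$ is the divisor function. The symbol $\E$ denotes an average; for a periodic function of $n$, the expression $\E_n$ is the mean over a period. Implied constants may depend on $P_1$ and $P_2$, and $o(1)$ refers to the limit $L\to\infty$, where $L$ is the parameter introduced in Section \ref{parsec}.

\section{The proof of Theorem \ref{ergodic} and Corollary \ref{cor}}\label{ergsec}

By Theorem \ref{MainThm} there is an integer $N'\leq\exp(O((\log(2/\delta))^{O(1)}))$ such that every subset of $[N']^2$ of density at least $\delta/2$ contains a configuration (\ref{config}). For a point $\omega$ of the probability space, consider the set of $x\in[N']^2$ with $T_1^{x_1}T_2^{x_2}\omega\in A$. Its expected density is at least $\delta$, so with probability at least $\delta/2$ it contains a configuration. There are at most $N'^3$ choices for $(x_1,x_2,n)$, and hence one of them occurs with probability at least $\delta/(2N'^3)$. Since $T_1^{x_1}T_2^{x_2}$ preserves $\mu$, Theorem \ref{ergodic} follows.

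For Corollary \ref{cor}, apply Theorem \ref{MainThm} to $\{x\in[2N]^2: x_1+x_2-N\in A\}$, which has at least $N|A|$ elements.\qed

\section{The proof of Theorem \ref{MainThm}}\label{mainsec}

\subsection{Weyl's inequality, spread functions and the large sieve}\label{parsec}

\subsubsection{Weyl's inequality}
For $i=1,2$, let $\mathfrak M_i(X,M)$ be the set of points of $\R/\Z$ within distance $XM^{-k_i}$ of a fraction with denominator at most $X$. We use the multilinear Weyl inequality of \cite{KMPWW} for two functions, with exponents $p_1=p_2=2$ and $p=1$.

\begin{thm}[Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}]\label{weyl}
There exists $c_0=c_0(P_1,P_2)\in(0,1/2]$ such that the following holds. Let $1\leq X\leq M$ and $h_1,h_2\in\ell^2(\Z^2)$. Suppose that, for some $i\in\{1,2\}$, the Fourier transform of $h_i$ in the $i$th variable vanishes on $\mathfrak M_i(X,M)$. Then
\[\sum_{x\in\Z^2}\Bigl|\E_{n\in[M]}\,h_1(x_1+P_1(n),x_2)\,h_2(x_1,x_2+P_2(n))\Bigr|\ll X^{-c_0}\|h_1\|_{\ell^2}\|h_2\|_{\ell^2}.\]
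\end{thm}

Let $L$ be an integer that is sufficiently large in terms of $P_1$ and $P_2$, and put
\begin{equation}\label{par}
k=\max\{k_1,k_2\},\qquad \kappa=\frac{c_0}{200k},\qquad w=L^{50/\kappa},\qquad \eta=\frac1{\log w}=\frac{\kappa}{50\log L},\qquad Q=2^{L^3}.
\end{equation}
We assume that $A_0\subseteq[N]^2$ contains no configuration (\ref{config}) and that
\begin{equation}\label{hyp}
|A_0|\geq 2e^{-L}N^2,\qquad \log N\geq w^5,
\end{equation}
and we shall reach a contradiction. Theorem \ref{MainThm} then follows on taking $L=\lfloor(\log N)^{\kappa/250}\rfloor$.

\subsubsection{Spread functions and the large sieve}
Let $q$ be a positive integer divisible by every prime up to $w$. Call $r\in\N$ \emph{admissible} if it is coprime to $q$. Such an $r$ has at most $\eta\log r$ prime factors, counted with multiplicity, and so
\begin{equation}\label{tau}
\tau(r)\leq r^{\eta}.
\end{equation}
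Let $\FF(X)$ be the set of $\theta\in\Q/\Z$ whose denominator is admissible and at most $X$. Thus $\FF(X)=\{0\}$ for $1\le X\leq w$.

Let $D$ be an arithmetic progression with at least $Q^9$ terms, whose common difference has no prime factors other than those of $q$. We call a function $g:D\to[0,e^{L^2}]$ \emph{spread} if
\begin{equation}\label{spread}
\frac r{|D|}\sum_{\substack{t\in D\\ t\equiv b\ (r)}}g(t)\leq 8r^{2\eta}
\end{equation}
for every admissible $r\leq Q^4$ and every $b$. The following is proved in Appendix \ref{appA}.

\begin{propn}\label{sieve}
If $g$ is spread on $D$ and $w\leq X\leq Q$, then for all complex numbers $z_\theta$
\begin{equation}\label{sieve1}
\E_{t\in D}\,g(t)\Bigl|\sum_{\theta\in\FF(X)}z_\theta e(\theta t)\Bigr|^2\leq X^{\kappa}\sum_{\theta\in\FF(X)}|z_\theta|^2 .
\end{equation}
Moreover
\begin{equation}\label{sieve2}
\sum_{\theta\in\FF(X)}\bigl|\E_{t\in D}\,g(t)e(-\theta t)\bigr|^2\leq 8X^{\kappa}.
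\end{equation}
\end{propn}

\subsection{Decomposition}
Given $q$ as above and $M\in\N$, put
\[R=R(q)=\prod_{p\mid q}p^{L^3},\qquad H_i=M^{k_i},\qquad I_i=[H_i].\]
Cut $I_i$ into $Q^4$ intervals whose lengths differ by at most one, and cut each of these into residue classes modulo $R$. We call the resulting progressions \emph{cells}. For admissible $r\leq Q^4$, an \emph{$r$-piece} of $I_i$ is either $I_i$ itself or the intersection of a cell with a residue class modulo $r$.

\begin{propn}\label{regular}
There exist $q$ and $M$, with $q$ divisible by every prime up to $w$ and
\begin{equation}\label{sizes}
R\leq e^{w^2},\qquad M\geq e^{w^4},
\end{equation}
together with sets $B_i\subseteq I_i$ and a set $A\subseteq B_1\times B_2$ containing no configuration (\ref{config}), such that the following hold with $\beta_i=|B_i|/H_i$ and $\alpha=|A|/(|B_1||B_2|)$.
\begin{itemize}
\item[(i)] $\alpha\geq e^{-L}$ and $\alpha\beta_1\beta_2\geq e^{-L^2}$.
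\item[(ii)] $|A\cap(U\times B_2)|\geq(1-1/L)\,\alpha|U||B_2|$ for all $U\subseteq B_1$, and likewise with the coordinates exchanged.
\item[(iii)] If $E_1,E_2$ are $r$-pieces, $U_i\subseteq B_i\cap E_i$ and $u_i=|U_i|/(\beta_i|E_i|)$, then
\begin{equation}\label{key}
\frac{|A\cap(U_1\times U_2)|}{\alpha\beta_1\beta_2|E_1||E_2|}\leq(1+3L^{-2})\,r^{\eta/L}\,(u_1u_2)^{1-1/L}.
\end{equation}
\end{itemize}
\end{propn}

\begin{proof}
For $q,M\in\N$ define
\[\NN(q,M)=\max_{U_1,U_2}\frac{|A_0\cap(U_1\times U_2)|}{(|U_1||U_2|)^{1-1/L}\,(M^{k_1+k_2})^{1/L}},\]
where $U_i$ ranges over the non-empty subsets of progressions with $M^{k_i}$ terms and difference $q^{k_i}$. We call such progressions tiles. Clearly $\NN(q,M)\leq1$.

Suppose that $E_i$ is a progression whose difference $\Delta_i$ divides $q^{k_i}$, and that $\Delta_i|E_i|\geq4L(qM)^{k_i}$. Then $E_i$ is covered by disjoint tiles of total size at most $|E_i|+(qM)^{k_i}/\Delta_i\leq(1+\frac1{4L})|E_i|$. Summing over pairs of tiles and using H\"older's inequality, we get
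\begin{equation}\label{tile}
|A_0\cap(U_1\times U_2)|\leq(1+L^{-2})\,\NN(q,M)\,(|U_1||U_2|)^{1-1/L}(|E_1||E_2|)^{1/L}
\end{equation}
for all $U_i\subseteq E_i$.

Start with $q=\prod_{p\leq w}p\leq e^{2w}$ and $M=\lfloor N^{1/(2k)}\rfloor$. By (\ref{hyp}), and (\ref{tile}) with $U_i=E_i=[N]$, we have $\NN(q,M)\geq e^{-L}$. Write $M'=\lfloor Me^{-w^3}\rfloor$. For as long as there is an $r\leq Q^4$ coprime to $q$ with
\[\NN(qRr,M')>(1+L^{-2})\,r^{\eta/L}\,\NN(q,M),\]
where $R=R(q)$, replace $(q,M)$ by $(qRr,M')$. Since $\NN\leq1$, this happens at most $2L^3$ times, and the product of the numbers $r$ used is at most $e^{L^2/\eta}\leq e^{L^3}$. So at every stage
\[\log R\leq L^3(2w+L^3)\leq w^2,\qquad \log M\geq \frac{w^5}{3k}-2L^3(w^3+1)\geq w^4.\]

When the process has stopped, let $B_1,B_2$ attain the maximum defining $\NN(q,M)$, and put $A=A_0\cap(B_1\times B_2)$. Identify a tile containing $B_i$ with $I_i$ by the increasing affine bijection. Since $P_i(qn)=q^{k_i}P_i(n)$, the rescaled set $A$ contains no configuration.

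We have $\alpha(\beta_1\beta_2)^{1/L}=\NN(q,M)\geq e^{-L}$, which gives (i). If $U\subseteq B_1$ and $u=|U|/|B_1|$, then maximality gives
\[|A\cap((B_1\setminus U)\times B_2)|\leq(1-u)^{1-1/L}|A|\leq\bigl(1-(1-1/L)u\bigr)|A|,\]
which is (ii). Finally, in the new coordinates the tiles for $(qRr,M')$ have difference $(Rr)^{k_i}$, and $(RrM')^{k_i}\leq Rre^{-w^3}H_i$. An $r$-piece $E_i$ has difference $\Delta_i\in\{1,Rr\}$, and $\Delta_i|E_i|\geq H_i/(2Q^4)$. So (\ref{tile}) applies with $(qRr,M')$ in place of $(q,M)$. Combined with the stopping condition, it gives (iii).
\end{proof}

We fix these objects for the rest of the proof. By (\ref{sizes}), any fixed power of $e^{L^2}QR$ is $M^{o(1)}$. In particular, all cells $D\subseteq I_i$ have the same size up to a factor $1+o(1)$, and each $r$-piece inside $D$ has size $(1+o(1))|D|/r$.

Put $g_i=1_A/(\alpha\beta_i)$, so that $0\leq g_i\leq e^{L^2}$. Let $\bar g_1(x)$ be the average of $g_1(\cdot,x_2)$ over the cell containing $x_1$. Here and below, each definition or statement made for the first coordinate is also made, symmetrically, for the second.

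\begin{lem}\label{rows}
\begin{itemize}
\item[(i)] Every $r$-piece $E\subseteq I_1$ satisfies $|B_1\cap E|\leq3r^\eta\beta_1|E|$.
\item[(ii)] For each cell $D\subseteq I_1$, the function $g_1(\cdot,x_2)$ is spread on $D$ for all but a proportion $2^{1-L}$ of $x_2\in B_2$.
\item[(iii)] $\E_{x_1\in I_1}\E_{x_2\in B_2}|\bar g_1(x)-1|=o(1)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $E$ be an $r$-piece and $t_E=|B_1\cap E|/(\beta_1|E|)$. Let $V\subseteq B_2$ and $v=|V|/|B_2|$. Then (\ref{key}) with $E_2=I_2$ reads
\begin{equation}\label{key2}
\E_{x_2\in B_2}1_V(x_2)\,\E_{x_1\in E}\,g_1(x)\leq(1+3L^{-2})\,r^{\eta/L}(t_Ev)^{1-1/L}.
\end{equation}
When $V=B_2$, the left side is at least $(1-1/L)t_E$ by Proposition \ref{regular}(ii). Hence $t_E\leq(e+o(1))r^\eta$, which proves (i).

Next let $E\subseteq D$, and let $V$ be the set of $x_2$ for which $g_1(\cdot,x_2)$ violates (\ref{spread}) on the class $E$. The left side of (\ref{key2}) is then at least $7r^{2\eta}v$. Using (i), we find that $v\leq2^{-L}r^{-\eta(L-1)}\leq2^{-L}r^{-3}$. Summing over the $r$ classes and then over $r$ proves (ii).

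For (iii), let $D$ be the cell containing a uniformly random point of $I_1$. Then $0\le t_D\leq3$ and $\E\, t_D=1$. The mean of $\bar g_1$ on $I_1\times B_2$ is $1$, so (\ref{key2}) with $r=1$ and $V=B_2$ gives $\E\, t_D^{1-1/L}\geq1-3L^{-2}$. By Taylor's theorem,
\[t^{1-1/L}\leq1+(1-1/L)(t-1)-\frac{(t-1)^2}{36L}\qquad(0\leq t\leq3),\]
and therefore $\E(t_D-1)^2\ll1/L$. Now apply (\ref{key2}) to each $D$, with $V$ the set of $x_2$ such that $\bar g_1>1$ on $D\times\{x_2\}$. Since $z^{1-1/L}\leq z+1/L$ for $z\geq0$, the mean of $\max\{\bar g_1-1,0\}$ is at most $\E|t_D-1|+O(1/L)=o(1)$. This proves (iii), because $\bar g_1-1$ has mean zero.
\end{proof}

We now discard the parts that are not spread. Put $f_1(x)=g_1(x)$ if $g_1(\cdot,x_2)$ is spread on the cell containing $x_1$, and $f_1(x)=0$ otherwise. Then $f_1(\cdot,x_2)$ is spread on every cell, for every $x_2$. For a cell $D\subseteq I_1$ and $t\in\Z$ define
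\[\widehat f_1^{\,D}(\theta,x_2)=\E_{x_1\in D}\,f_1(x_1,x_2)e(-\theta x_1),\qquad F_1^D(t,x_2)=\sum_{\theta\in\FF(Q)}\widehat f_1^{\,D}(\theta,x_2)\,e(\theta t).\]
For $x_1\in D$ put $F_1(x)=F_1^D(x)$ and $\bar f_1(x)=\widehat f_1^{\,D}(0,x_2)$. We extend $f_1$, $F_1$ and $\bar f_1$ by zero to $\Z^2$. Our decomposition is
\[f_i=\bar f_i+(F_i-\bar f_i)+(f_i-F_i).\]
By (\ref{spread}) with $r=1$, and by Lemma \ref{rows},
\begin{equation}\label{fbar}
|\widehat f_1^{\,D}|\leq8,\qquad |F_1^D|\leq8Q^2,\qquad \E_{x_1\in I_1}\E_{x_2\in B_2}|\bar f_1(x)-1|=o(1).
\end{equation}

Finally, let $\nu(x)=1/(\alpha\beta_1\beta_2)$ if $f_1(x)f_2(x)\neq0$, and $\nu(x)=0$ otherwise. Then
\begin{equation}\label{nu}
\nu\leq e^{L^2},\qquad\nu\leq f_1/\beta_2,\qquad\nu\leq f_2/\beta_1,\qquad\E_{x\in I_1\times I_2}\,\nu(x)=1-o(1).
\end{equation}
The last relation holds because, by (\ref{fbar}), each $f_i$ is non-zero on all but $o(|A|)$ points of $A$.

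\subsection{Proof of Theorem \ref{MainThm}}
Let $M_1=\lfloor M/(100\max_i|a_i|)\rfloor$, so that $|P_i(n)|\leq H_i/100$ for $n\in[M_1]$. Define
\[\Lambda(h_1,h_2)=\E_{x\in I_1\times I_2}\,\E_{n\in[M_1]}\,\nu(x)\,h_1(x_1+P_1(n),x_2)\,h_2(x_1,x_2+P_2(n)).\]
The theorem follows from the next three lemmas.

\begin{lem}[Main term estimate]\label{main}
$\Lambda(\bar f_1,\bar f_2)\geq1/5$.
\end{lem}

\begin{lem}[First error term estimate]\label{minor}
$\Lambda(f_1,f_2)=\Lambda(F_1,F_2)+o(1)$.
\end{lem}

\begin{lem}[Second error term estimate]\label{major}
$\Lambda(F_1,F_2)=\Lambda(\bar f_1,\bar f_2)+o(1)$.
\end{lem}

Together they show that $\Lambda(f_1,f_2)>0$ when $L$ is large. But $\nu$, $f_1$ and $f_2$ are supported on $A$, which contains no configuration (\ref{config}). This is the required contradiction.\qed

\section{The proof of Lemmas \ref{main}, \ref{minor} and \ref{major}}\label{lemsec}

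\subsection{Proof of Lemma \ref{main}}
Fix $n\in[M_1]$ and put $h=P_1(n)$. By (\ref{nu}),
\begin{equation}\label{poor}
\E_{x\in I_1\times I_2}\,\nu(x)1_{\bar f_1(x_1+h,x_2)<1/2}\leq\E_{x_1\in I_1}\E_{x_2\in B_2}\,f_1(x)1_{\bar f_1(x_1+h,x_2)<1/2}.
\end{equation}
Call a pair $(D,x_2)$, with $D$ a cell and $x_2\in B_2$, \emph{poor} if $\bar f_1<1/2$ on $D\times\{x_2\}$. By (\ref{fbar}), the proportion of poor pairs is $o(1)$.

The set $D\times\{x_2\}$ contributes to (\ref{poor}) only if $D+h\not\subseteq I_1$, or if $D+h$ meets a cell $D'$ such that $(D',x_2)$ is poor. The first case occurs for a proportion at most $1/100+o(1)$ of the pairs. The second occurs for a proportion $o(1)$, since each $D'$ meets at most two of the sets $D+h$. The mean of $f_1$ on $D\times\{x_2\}$ is at most $8$, so (\ref{poor}) is at most $0.08+o(1)$.

The same bound holds in the second coordinate. Hence the two factors $\bar f_i$ in $\Lambda$ are both at least $1/2$ on a set of $\nu$-mass at least $0.84-o(1)\geq 4/5$.\qed

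\subsection{Proof of Lemma \ref{minor}}
Fix $x_2\in I_2$ and a cell $D\subseteq I_1$. If $\theta,\theta'\in\FF(Q)$ are distinct, then $R(\theta-\theta')$ is non-zero and has denominator at most $Q^2$. Thus $|\E_{t\in D}e((\theta-\theta')t)|\leq Q^2/|D|$. It follows that
\begin{equation}\label{orth}
\E_{t\in D}(f_1-F_1)(t,x_2)\,e(-\theta t)\ll Q^4/|D|\qquad(\theta\in\FF(Q)),
\end{equation}
and, by (\ref{sieve2}), that $\E_{t\in D}|F_1(t,x_2)|^2\ll Q^\kappa$. We also have $f_1\leq e^{L^2}\leq Q^{\kappa/2}$. In particular, the functions $f_i$ and $F_i$ have squared $\ell^2$ norms $O(Q^\kappa H_1H_2)$.

Let $\xi\in\mathfrak M_1(Q,M_1)$. Every integer up to $Q$ that is composed of primes dividing $q$ is a divisor of $R$. So $\xi=\theta+\theta'+O(Q/H_1)$ with $\theta\in\FF(Q)$ and $R\theta'=0$. A cell lies in one class modulo $R$ and has diameter $O(H_1/Q^4)$. On each cell, therefore, $e(-\xi t)$ is a unimodular constant times $e(-\theta t)+O(Q^{-3})$. With (\ref{orth}) this gives
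\[\sum_{t\in\Z}(f_1-F_1)(t,x_2)\,e(-\xi t)\ll Q^{-5/2}H_1.\]

The set $\mathfrak M_1(Q,M_1)$ has measure $O(Q^3/H_1)$. By Plancherel's theorem we may write $f_1-F_1=h+h'$, where the Fourier transform of $h$ in the first variable vanishes on this set, and
\[\|h\|_{\ell^2}^2\ll Q^\kappa H_1H_2,\qquad\|h'\|_{\ell^2}^2\ll Q^{-2}H_1H_2.\]
Applying Theorem \ref{weyl} to $h$, and the Cauchy--Schwarz inequality to $h'$, we obtain
\[\Lambda(f_1-F_1,f_2)\ll e^{L^2}\bigl(Q^{\kappa-c_0}+Q^{\kappa/2-1}\bigr)=o(1).\]
In the same way $\Lambda(F_1,f_2-F_2)=o(1)$.\qed

\subsection{A bilinear estimate}\label{bilsec}
In the last proof we could afford the trivial bound $\nu\leq e^{L^2}$. For denominators much smaller than $Q$ we cannot, and we use the following proposition instead.

Fix cells $D_1\subseteq I_1$ and $D_2\subseteq I_2$, and a function $0\leq\nu'\leq\nu$. Write
\[\langle h\rangle=\E_{x\in D_1\times D_2}\,\nu'(x)h(x).\]
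We consider functions of the form
\[\phi(t,x_2)=\sum_{\theta\in\FF(X)}\widehat\phi(\theta,x_2)e(\theta t),\qquad\psi(x_1,t)=\sum_{\theta\in\FF(X)}\widehat\psi(x_1,\theta)e(\theta t),\]
with arbitrary coefficients, and we put
\[\|\phi\|^2=\frac1{\beta_2|D_2|}\sum_{x_2\in B_2\cap D_2}\sum_\theta|\widehat\phi(\theta,x_2)|^2,\qquad
\|\psi\|^2=\frac1{\beta_1|D_1|}\sum_{x_1\in B_1\cap D_1}\sum_\theta|\widehat\psi(x_1,\theta)|^2.\]
Define the complete average
\[\BB(\phi,\psi)(x)=\E_n\,\phi(x_1+P_1(n),x_2)\,\psi(x_1,x_2+P_2(n)).\]

\begin{propn}\label{bilinear}
Let $w\leq X\leq Q$. If one of $\phi,\psi$ involves only frequencies with denominator greater than $X/2$, then
\[|\langle\BB(\phi,\psi)\rangle|\ll X^{-8\kappa}\|\phi\|\|\psi\|.\]
\end{propn}

By symmetry we may assume that $\phi$ is the function with large denominators. Let $\phi_r$ and $\psi_r$ be the parts of $\phi$ and $\psi$ with denominator exactly $r$. We first treat a single pair of denominators.

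\begin{lem}\label{single}
If $X/2<r\leq X$ and $r'\leq X$ are admissible, then
\[|\langle\BB(\phi_r,\psi_{r'})\rangle|\ll X^{4\eta-c_0/2}\|\phi_r\|\|\psi_{r'}\|.\]
\end{lem}

\begin{proof}
Let $s=\lcm(r,r')\leq X^2$. For $b=(b_1,b_2)\in(\Z/s\Z)^2$, let $E_i$ be the $s$-piece $\{t\in D_i:t\equiv b_i\ (s)\}$. Let $\mu_i=\mu_{i,b_i}$ be the measure that gives mass $s/(\beta_i|D_i|)$ to each point of $B_i\cap E_i$. Then
\[\langle\BB(\phi_r,\psi_{r'})\rangle=\E_b\iint W_bK_b\,d\mu_1\,d\mu_2,\]
where $W_b$ is the restriction of $\beta_1\beta_2\nu'$ to $E_1\times E_2$, and
\[K_b(x_1,x_2)=\E_n\,\phi_r(b_1+P_1(n),x_2)\,\psi_{r'}(x_1,b_2+P_2(n)).\]
Regard $W_b$ and $K_b$ as kernels of operators from $L^2(\mu_2)$ to $L^2(\mu_1)$, and write $\|\cdot\|_{S_p}$ for the $\ell^p$ norm of the singular values. H\"older's inequality for these norms gives
\begin{equation}\label{schatten}
\Bigl|\iint W_bK_b\,d\mu_1\,d\mu_2\Bigr|\leq\|W_b\|_{S_4}\|K_b\|_{S_{4/3}}\leq\|W_b\|_{S_4}\|K_b\|_{S_1}^{1/2}\|K_b\|_{S_2}^{1/2}.
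\end{equation}
We estimate the three norms in turn.

\emph{The $S_4$ norm.} Let $A_b\subseteq A$ be the support of $\nu$ in $E_1\times E_2$, so that $0\leq W_b\leq1_{A_b}/\alpha$. For $x\in A_b$ put
\[U_1(x)=\{t:(t,x_2)\in A_b\},\qquad U_2(x)=\{t:(x_1,t)\in A_b\}.\]
Since $f_i=1/(\alpha\beta_i)$ on $A_b$, condition (\ref{spread}) gives $\mu_i(U_i(x))\leq8\alpha s^{2\eta}$. By (\ref{key}), and because $\alpha^{-1/L}\leq e$,
\[(\mu_1\times\mu_2)\bigl(A\cap(U_1(x)\times U_2(x))\bigr)\ll\alpha s^{\eta/L}(\alpha^2s^{4\eta})^{1-1/L}\ll\alpha^3s^{5\eta}.\]
By Lemma \ref{rows}(i), the total mass of $\mu_2$ is $O(s^\eta)$, so $(\mu_1\times\mu_2)(A_b)\ll\alpha s^{3\eta}$. Therefore
\[\|W_b\|_{S_4}^4=\int W_b(x_1,x_2)W_b(x_1',x_2)W_b(x_1,x_2')W_b(x_1',x_2')\ll\alpha^{-4}\cdot\alpha s^{3\eta}\cdot\alpha^3s^{5\eta}=s^{8\eta},\]
where $x_i$ and $x_i'$ are integrated against $\mu_i$. Thus $\|W_b\|_{S_4}\ll X^{4\eta}$ for every $b$.

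\emph{The $S_1$ norm.} The kernel $K_b$ is an average of kernels of rank at most one. Hence
\[\E_b\|K_b\|_{S_1}\leq\E_n\E_b\,\|\phi_r(b_1+P_1(n),\cdot)\|_{L^2(\mu_2)}\|\psi_{r'}(\cdot,b_2+P_2(n))\|_{L^2(\mu_1)}\leq\|\phi_r\|\|\psi_{r'}\|,\]
by the Cauchy--Schwarz inequality and Parseval's identity modulo $s$.

\emph{The $S_2$ norm.} This is the norm of $K_b$ in $L^2(\mu_1\times\mu_2)$. We use the randomization device of Marcinkiewicz and Zygmund. Take independent uniform random signs $\epsilon_1(x_1)$ and $\epsilon_2(x_2)$, and define functions on $(\Z/s\Z)^2$ by
\begin{align*}
\Phi(t,b_2)&=\sum_{x_2}\epsilon_2(x_2)\,\mu_{2,b_2}(\{x_2\})^{1/2}\,\phi_r(t,x_2),\\
\Psi(b_1,t)&=\sum_{x_1}\epsilon_1(x_1)\,\mu_{1,b_1}(\{x_1\})^{1/2}\,\psi_{r'}(x_1,t).
\end{align*}
With $\|\cdot\|_2$ taken with respect to the uniform probability measure, we have $\E_\epsilon\|\Phi\|_2^2=\|\phi_r\|^2$ and $\E_\epsilon\|\Psi\|_2^2=\|\psi_{r'}\|^2$. Put
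\begin{align*}
Z_b&=\E_n\,\Phi(b_1+P_1(n),b_2)\,\Psi(b_1,b_2+P_2(n))\\
&=\sum_{x_1,x_2}\epsilon_1(x_1)\epsilon_2(x_2)\bigl(\mu_1(\{x_1\})\mu_2(\{x_2\})\bigr)^{1/2}K_b(x_1,x_2).
\end{align*}
Then $\E_\epsilon|Z_b|^2=\|K_b\|_{S_2}^2$ and $\E_\epsilon|Z_b|^4\leq9\|K_b\|_{S_2}^4$. By H\"older's inequality, $\|K_b\|_{S_2}\leq3\,\E_\epsilon|Z_b|$. In its first variable, $\Phi$ involves only frequencies with denominator $r>X/2$. So Lemma \ref{periodic} gives
\[\E_b\|K_b\|_{S_2}\leq3\,\E_\epsilon\E_b|Z_b|\ll X^{-c_0}\,\E_\epsilon\|\Phi\|_2\|\Psi\|_2\leq X^{-c_0}\|\phi_r\|\|\psi_{r'}\|.\]

The lemma follows on averaging (\ref{schatten}) over $b$ and using the Cauchy--Schwarz inequality.
\end{proof}

There are too many pairs $(r,r')$ for us to sum this bound over all of them. We use it only when $r$ and $r'$ have a very large common factor, and treat the other pairs together by the large sieve.

\begin{proof}[Proof of Proposition \ref{bilinear}]
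Put $\sigma=c_0/4=50k\kappa$ and $Y=X^{1-\sigma}$. For $\theta,\xi\in\Q/\Z$ let
\[G_i(\theta,\xi)=\E_n\,e(\theta P_i(n)-\xi n).\]
The Fourier coefficients in $n$ of the two factors in $\BB(\phi,\psi)(x)$ are
\[V_1(x,\xi)=\sum_\theta\widehat\phi(\theta,x_2)G_1(\theta,\xi)e(\theta x_1),\qquad V_2(x,\xi)=\sum_\theta\widehat\psi(x_1,\theta)G_2(\theta,\xi)e(\theta x_2).\]
Thus $\BB(\phi,\psi)(x)=\sum_\xi V_1(x,\xi)V_2(x,-\xi)$. Let $\BB^\flat(\phi,\psi)$ be the part of this finite sum with $\den\xi\leq Y$.

We have $\nu'\leq f_1/\beta_2$, and $f_1(\cdot,x_2)$ is spread on $D_1$ and vanishes unless $x_2\in B_2$. Applying (\ref{sieve1}) for each $x_2$ and each $\xi$, we get
\[\Bigl\langle\sum_{\den\xi\leq Y}|V_1(\cdot,\xi)|^2\Bigr\rangle\leq X^\kappa\|\phi\|^2\max_{\theta\in\FF(X)\setminus\FF(X/2)}\ \sum_{\den\xi\leq Y}|G_1(\theta,\xi)|^2\ll X^{\kappa+2\eta-\sigma/(2k)}\|\phi\|^2.\]
The last step uses Lemma \ref{gauss} and (\ref{tau}); note that admissible numbers are coprime to $a_ik_i$, as $w$ is large. Since $\sum_\xi|G_2(\theta,\xi)|^2=1$, the same argument gives $\langle\sum_\xi|V_2(\cdot,\xi)|^2\rangle\leq X^\kappa\|\psi\|^2$. By the Cauchy--Schwarz inequality,
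\begin{equation}\label{flat}
|\langle\BB^\flat(\phi,\psi)\rangle|\ll X^{\kappa+\eta-\sigma/(4k)}\|\phi\|\|\psi\|\leq X^{-10\kappa}\|\phi\|\|\psi\|.
\end{equation}
This bound remains valid if $\phi$ and $\psi$ are replaced by any of their subsums.

Only those $\xi$ whose denominator divides $\gcd(r,r')$ contribute to $\BB(\phi_r,\psi_{r'})$. So $\BB(\phi_r,\psi_{r'})=\BB^\flat(\phi_r,\psi_{r'})$ whenever $\gcd(r,r')\leq Y$. By M\"obius inversion there are numbers $\lambda_d$, with $|\lambda_d|\leq\tau(d)$, such that $\sum_{d\mid m}\lambda_d=1_{m\leq Y}$ for all $m\in\N$. Writing $\phi^{(d)}=\sum_{r:\,d\mid r}\phi_r$, and defining $\psi^{(d)}$ similarly, we obtain
\begin{equation}\label{split}
\BB(\phi,\psi)=\sum_d\lambda_d\,\BB^\flat(\phi^{(d)},\psi^{(d)})+\sum_{\gcd(r,r')>Y}\BB(\phi_r,\psi_{r'}).
\end{equation}
Here $d$, $r$ and $r'$ run over admissible numbers up to $X$.

By (\ref{tau}) we have $|\lambda_d|\leq X^\eta$ and $\sum_d\|\phi^{(d)}\|^2\leq X^\eta\|\phi\|^2$, and similarly for $\psi$. So by (\ref{flat}) the first sum in (\ref{split}) contributes $O(X^{2\eta-10\kappa}\|\phi\|\|\psi\|)$.

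In the second sum, each $r$ is paired with at most $\tau(r)X/Y\leq X^{\eta+\sigma}$ values of $r'$, and vice versa. By Lemma \ref{single} and the Cauchy--Schwarz inequality, this sum contributes
\[\ll X^{5\eta+\sigma-c_0/2}\|\phi\|\|\psi\|=X^{5\eta-50k\kappa}\|\phi\|\|\psi\|.\]
Both bounds are acceptable, since $\eta\leq\kappa$.
\end{proof}

\subsection{Proof of Lemma \ref{major}}
Partition $[M_1]$ into progressions $J$ with difference $R$ and with $M^{1/2}\leq|J|\leq3M^{1/2}$. It suffices to prove the lemma with $n$ averaged over a single such $J$. Fix $n_J\in J$.

For $n\in J$, the difference $P_i(n)-P_i(n_J)$ is a multiple of $R$ of size $O(RM^{-1/2}H_i)$. So, for all but a proportion $O(Q^4RM^{-1/2})$ of $x_i\in I_i$, the points $x_i+P_i(n)$ with $n\in J$ either all lie in one cell or all lie outside $I_i$. Let $D_i'$ be the cell containing $x_i+P_i(n_J)$. By (\ref{fbar}) and (\ref{nu}), we make an error $O(e^{L^2}Q^8RM^{-1/2})=o(1)$ if we replace $F_i$ by $F_i^{D_i'}$, and $\bar f_i$ by the constant term of $F_i^{D_i'}$. Both are taken to be zero if there is no such cell.

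For $\theta,\theta'\in\FF(Q)$, the function $n\mapsto e(\theta P_1(n)+\theta'P_2(n))$ has a period that is at most $Q^2$ and coprime to $R$. We may therefore replace the average over $J$ by the complete average $\E_n$, with a further error $O(e^{L^2}Q^6/|J|)=o(1)$.

As $x$ ranges over a product of cells $D_1\times D_2$, the pair $(D_1',D_2')$ takes at most four values. Fix one of them, and let $\nu'$ be the restriction of $\nu$ to the corresponding set of $x$. Let $\phi^X$ and $\psi^X$ be the parts of $F_1^{D_1'}$ and $F_2^{D_2'}$ with frequencies in $\FF(X)$. It remains to show, uniformly in all these choices, that
\begin{equation}\label{last}
\langle\BB(\phi^Q,\psi^Q)\rangle-\langle\BB(\phi^1,\psi^1)\rangle=o(1).
\end{equation}

Since $\FF(w)=\{0\}$, the left side of (\ref{last}) is the sum of
\[\langle\BB(\phi^X-\phi^{X/2},\psi^X)\rangle+\langle\BB(\phi^{X/2},\psi^X-\psi^{X/2})\rangle\]
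over the powers of two with $w<X\leq Q$. By (\ref{sieve2}) and Lemma \ref{rows}(i), both $\|\phi^X\|^2$ and $\|\psi^X\|^2$ are at most $24X^\kappa$. So each summand is $O(X^{-7\kappa})$ by Proposition \ref{bilinear}, and the sum is $O(w^{-7\kappa})=o(1)$.\qed

\appendix

\section{A large sieve inequality for spread functions}\label{appA}

We prove Proposition \ref{sieve} by bounding the best constant at level $X$ in terms of the square root of the best constant at level $X^2$. After a few such steps the level is so large that the classical large sieve suffices.

\begin{proof}[Proof of Proposition \ref{sieve}]
For $w\leq X\leq Q^2$, let $\Delta(X)$ be the least constant such that
\begin{equation}\label{Delta}
\frac s{|D|}\sum_{\substack{t\in D\\t\equiv b\ (s)}}g(t)\Bigl|\sum_\theta z_\theta e(\theta t)\Bigr|^2\leq\Delta(X)\sum_\theta|z_\theta|^2
\end{equation}
for all admissible $s\leq X^2$, all $b$, and all $z$ supported on those $\theta\in\FF(X)$ whose denominator is coprime to $s$. For the same $s$ and $b$, write
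\[g_{s,b}(\theta)=\frac s{|D|}\sum_{\substack{t\in D\\t\equiv b\ (s)}}g(t)e(\theta t).\]
Taking $z_\theta=\overline{g_{s,b}(\theta)}$ and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{dual}
\sum_{\substack{\theta\in\FF(X)\\ \gcd(\den\theta,s)=1}}|g_{s,b}(\theta)|^2\leq g_{s,b}(0)\,\Delta(X).
\end{equation}
Since $g_{1,0}(0)\leq8$, both parts of the proposition will follow once we show that $\Delta(X)\leq X^\kappa$ for $w\leq X\leq Q$.

In (\ref{Delta}), $t$ runs over a progression with at most $|D|/s+1$ terms, whose difference is coprime to all the denominators that occur. After parametrizing this progression, the frequencies are distinct and $X^{-2}$-separated. The classical large sieve inequality \cite{Mo} therefore gives
\begin{equation}\label{base}
\Delta(X)\leq e^{L^2}\Bigl(1+\frac{X^2(1+X^2)}{|D|}\Bigr)\leq2e^{L^2}\leq Q^{2/L}\qquad(X\leq Q^2).
\end{equation}

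We claim that
\begin{equation}\label{rec}
\Delta(X)\leq X^{9\eta}\,\Delta(X^2)^{1/2}\qquad(w\leq X\leq Q).
\end{equation}
Expand the square in (\ref{Delta}) as a sum over pairs $\theta,\theta'$. Write $\den\theta=um$ and $\den\theta'=u'm'$, where $u$ and $u'$ contain the full powers of those primes that divide both denominators. Then $u$ and $u'$ have the same prime factors, and $uu'$, $m$, $m'$ are pairwise coprime. There are unique decompositions $\theta=\rho+\xi$ and $\theta'=\rho'+\xi'$ in which $\rho,\xi,\rho',\xi'$ have denominators $u,m,u',m'$ respectively.

Fix $u$ and $u'$, and put $s'=s\cdot\lcm(u,u')\leq X^4$. For $\xi$ with denominator coprime to $u$, let
\[z_u(b',\xi)=\sum_{\den\rho=u}z_{\rho+\xi}\,e(\rho b').\]
The terms belonging to $(u,u')$ add up to
\begin{equation}\label{uu}
\E_{b'}\sum_{\xi,\xi'}z_u(b',\xi)\,\overline{z_{u'}(b',\xi')}\,g_{s',b'}(\xi-\xi').
\end{equation}
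Here $b'$ runs over the classes modulo $s'$ that reduce to $b$ modulo $s$, and $\xi,\xi'\in\FF(X)$ have denominators coprime to $s'$ and to each other.

The difference $\xi-\xi'$ has denominator $mm'\leq X^2$. Together with the factorization of this denominator, it determines $(\xi,\xi')$. So by (\ref{tau}) each difference occurs at most $X^{2\eta}$ times. By (\ref{dual}) at level $X^2$, and by (\ref{spread}),
\[\sum_{\xi,\xi'}|g_{s',b'}(\xi-\xi')|^2\leq X^{2\eta}\cdot8X^{8\eta}\,\Delta(X^2).\]
Since $u$ is coprime to $s$, the residue of $b'$ modulo $u$ is uniformly distributed. Hence $\E_{b'}\sum_\xi|z_u(b',\xi)|^2\leq Z_u^2$, where
\[Z_u^2=\sum_{\theta:\ u\mid\den\theta}|z_\theta|^2.\]
By the Cauchy--Schwarz inequality, (\ref{uu}) is at most $\sqrt8\,X^{5\eta}\Delta(X^2)^{1/2}Z_uZ_{u'}$ in absolute value.

The exponents in the factorization of an admissible $u'\leq X$ are positive integers with sum at most $\eta\log X$. So at most $2^{\eta\log X}\leq X^\eta$ such numbers have a given set of prime factors. Consequently
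\[\sum_{u,u'}Z_uZ_{u'}\leq X^\eta\sum_uZ_u^2\leq X^{2\eta}\sum_\theta|z_\theta|^2.\]
As $X^{2\eta}\geq e^2>\sqrt8$, this proves (\ref{rec}).

Now let $w\leq X\leq Q$, and let $j$ be the least integer with $X^{2^j}>Q$. Then $X^{2^j}\leq Q^2$ and $2^j\leq L^3$, so $j\leq5\log L$. Applying (\ref{rec}) $j$ times and then (\ref{base}), we get
\[\Delta(X)\leq X^{9j\eta}\,\Delta\bigl(X^{2^j}\bigr)^{2^{-j}}\leq X^{9j\eta+2/L}\leq X^{0.9\kappa+2/L}\leq X^\kappa.\qedhere\]
\end{proof}

\section{Two estimates for complete averages}\label{appB}

The first estimate is the periodic form of Theorem \ref{weyl}.

\begin{lem}\label{periodic}
Let $X\geq1$ and $\Phi,\Psi:(\Z/s\Z)^2\to\mathbb C$. Suppose that either $\Phi$ in its first variable, or $\Psi$ in its second, involves only frequencies with denominator greater than $X$. Then
\[\E_{b\in(\Z/s\Z)^2}\bigl|\E_n\,\Phi(b_1+P_1(n),b_2)\,\Psi(b_1,b_2+P_2(n))\bigr|\ll X^{-c_0}\|\Phi\|_2\|\Psi\|_2,\]
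uniformly in $s$.
\end{lem}

\begin{proof}
Let $\chi$ be a real Schwartz function on $\R^2$ with $\int\chi^2=1$ and with compactly supported Fourier transform. Put $h_1(x)=\Phi(x)\chi(x/T)$ and $h_2(x)=\Psi(x)\chi(x/T)$. For large $M$, the fractions whose denominator divides $s$ and exceeds $X$ lie at a positive distance from $\mathfrak M_i(X,M)$. So Theorem \ref{weyl} applies to $h_1,h_2$ once $T$ is large. Divide the resulting inequality by $T^2$, let $T\to\infty$, and then let $M\to\infty$.
\end{proof}

The second says that $e(\theta P_i(n))$ has little Fourier mass at denominators much smaller than that of $\theta$.

\begin{lem}\label{gauss}
If $\theta$ has denominator $r$ coprime to $a_ik_i$, and $Y\geq1$, then
\[\sum_{\den\xi\leq Y}\bigl|\E_n\,e(\theta P_i(n)-\xi n)\bigr|^2\ll\tau(r)^2\,(Y/r)^{1/(2k)}.\]
\end{lem}

\begin{proof}
Only those $\xi$ whose denominator divides $r$ contribute. Let $d\mid r$ with $d\leq Y$, and put $s=r/d$. By orthogonality,
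\[\sum_{\xi:\ d\xi=0}\bigl|\E_n\,e(\theta P_i(n)-\xi n)\bigr|^2=\E_n\E_h\,e\bigl(\theta(P_i(n+dh)-P_i(n))\bigr).\]
For fixed $n$, the phase is a polynomial in $h$ of degree at most $k$. Its linear coefficient $\theta da_ik_in^{k_i-1}$ has denominator $s/\gcd(s,n^{k_i-1})$. By Hua's estimate \cite[Theorem 7.1]{V}, the complete average of a rational polynomial phase of degree at most $k$ is $O(m^{-1/(2k)})$, where $m$ is the least common denominator of its non-constant coefficients. So the expression above is
\[\ll s^{-1/(2k)}\,\E_n\gcd(s,n^{k_i-1})^{1/(2k)}\leq s^{-1/(2k)}\,\E_n\gcd(s,n)\leq\tau(s)\,s^{-1/(2k)}.\]
Summing over $d$ completes the proof.
\end{proof}

\end{document}
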